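# The Computational and Descriptive Complexity of Revenue Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers $n$ items to one additive buyer whose item values are independent. Obtaining a $1-1/n$ fraction of the optimal revenue can require a menu of exponential size, and exact optimization is #P-hard. Neither fact rules out a near-optimal mechanism that is easy to describe, find and run. Babaioff, Gonczarowski and Nisan asked whether description languages stronger than menus can help. Daskalakis, Deckelbaum and Tzamos asked whether the problem has an FPTAS.

We prove that approximating the optimal revenue within a factor of $1-n^{-\delta}$ is PSPACE-complete for every fixed $\delta\in(0,1]$. This holds even if each item has at most six possible values and all numbers are written in unary. For some such distributions, *every* near-optimal mechanism solves a PSPACE-complete problem through the items that it hands out. We deduce that $(1-\varepsilon)$-approximate mechanisms always have circuits of size polynomial in the input length and $1/\varepsilon$ if and only if $\mathrm{PSPACE}\subseteq\mathrm{P/poly}$. We also prove that exact revenue maximization is EXP-complete, so that, unconditionally, it has no polynomial-time algorithm.

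## 1 Introduction

A pricing scheme is useful only if the seller can write it down and the buyer can work out what to purchase. Much of algorithmic mechanism design asks how much revenue these two requirements cost.

The basic test case has one seller, $n$ items, and one buyer. The buyer's values $v_1,\dots,v_n$ are drawn from a known product distribution $F=F_1\times\cdots\times F_n$, and her value for a set is the sum of her values for its items. With one item, a posted price is optimal (Myerson, 1981). With more, the better of selling separately and selling the grand bundle earns a constant fraction of the optimum (Babaioff et al., 2014), while the optimum itself may need infinitely many lotteries (Daskalakis et al., 2013).

Babaioff, Gonczarowski and Nisan (2017) explored the range between these extremes, using the *menu size* of Hart and Nisan (2013). They showed that a finite menu always obtains a $1-\varepsilon$ fraction of the optimum, and that $2^{\Omega(n)}$ entries can be necessary when $\varepsilon=1/n$. Their hard distribution, however, is sold optimally by charging $1$ per item, so the lower bound might reflect only the weakness of menus as a language. The second of their two main open problems asks whether a stronger language achieves more with descriptions of polynomial length. The algorithmic counterpart was raised by Daskalakis, Deckelbaum and Tzamos (2014), who proved that exact optimization is #P-hard and left open whether a fully polynomial-time approximation scheme (FPTAS) exists. Is near-optimal selling inherently complex, or is it only awkward to express as a menu?

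Our first result shows that it is as hard as any computation in polynomial space.

**Definition 1.1 (Rev; $\varepsilon$-Optimal; Plain).** We write $\mathrm{Rev}(F)$ for the largest expected revenue of an incentive-compatible and individually rational mechanism. A mechanism is *$\varepsilon$-optimal* if it earns at least $(1-\varepsilon)\mathrm{Rev}(F)$. A product distribution on $n$ items is *plain* if each $F_i$ is supported on at most six integers from $\{0,\dots,n\}$, with probabilities that are multiples of $1/n$.

All distributions in this paper are finitely supported. They are given by listing their marginals in rational numbers, and $|F|$ is the length of this list.

**Theorem 1.1.** *Fix $\delta\in(0,1]$. Given a plain distribution $F$ and a rational $B$, it is PSPACE-complete to distinguish $\mathrm{Rev}(F)\ge B$ from $\mathrm{Rev}(F)<(1-n^{-\delta})B$.*

This leaves the possibility that good mechanisms are hard to find but simple once found. Our second result addresses the mechanisms themselves. A *run* of a mechanism on a type $v$ returns the payment of $v$ and a random set of items with the prescribed allocation probabilities, arbitrarily correlated.

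**Theorem 1.2.** *Fix $\delta\in(0,1]$ and $\mathcal L\in\mathrm{PSPACE}$. There are plain distributions $F^1,F^2,\dots$, with $F^h$ computable in time $\mathrm{poly}(h)$, and a randomized polynomial-time algorithm with the following property. Given $w\in\{0,1\}^h$, the algorithm makes $h+1$ runs of an arbitrary $n^{-\delta}$-optimal mechanism for $F^h$, where $n$ is the number of items of $F^h$, and decides whether $w\in\mathcal L$ with error probability at most $1/4$.*

Polynomial space is also enough.

**Theorem 1.3.** *For every product distribution $F$ and every $\varepsilon\in(0,1)$, there is an $\varepsilon$-optimal mechanism with dyadic allocation probabilities whose revenue, and whose outcome at any given type, can be computed from $F$ and $\varepsilon$ in space $\mathrm{poly}(|F|,1/\varepsilon)$.*

Thus the optimal revenue has an FPTAS if and only if $\mathrm P=\mathrm{PSPACE}$. The two theorems also settle the question about descriptions when $\varepsilon$ is polynomially small. Say that a Boolean circuit *implements* a mechanism if it maps a type and random bits to a run. A polynomial-length description, in any language that can be executed in polynomial time, gives such a circuit of polynomial size.

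**Corollary 1.4.** *The following are equivalent.*

- *(a) $\mathrm{PSPACE}\subseteq\mathrm{P/poly}$.*
- *(b) For every product distribution $F$ and every $\varepsilon$, some $\varepsilon$-optimal mechanism is implemented by a circuit of size $\mathrm{poly}(|F|,1/\varepsilon)$.*
- *(c) For some $\delta\in(0,1]$, every plain distribution has an $n^{-\delta}$-optimal mechanism implemented by a circuit of size $\mathrm{poly}(n)$.*

It does not help to leave a hard optimization problem to the buyer. For example, if there were short descriptions under which she could find her purchase with an NP oracle, then Theorem 1.2 would give $\mathrm{PSPACE}\subseteq\mathrm{P^{NP}/poly}$.

What if no loss is allowed? The same construction determines the complexity of that problem too.

**Theorem 1.5.** *Deciding whether $\mathrm{Rev}(F)\ge B$ is EXP-complete, even for product distributions with at most six values per item. Given such a distribution, a type and an item, it is also EXP-hard to distinguish whether all optimal mechanisms allocate the item to the type with probability at least $1/5$, or all do so with probability at most $1/10$.*

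Since $\mathrm P\ne\mathrm{EXP}$, neither task has a polynomial-time algorithm.

Our lower bounds need $\varepsilon$ to shrink with $n$, and say nothing about fixed $\varepsilon$. Some such restriction is to be expected: for fixed $\varepsilon$ and constant support size, Kothari et al. (2019) find an $\varepsilon$-optimal mechanism in quasi-polynomial time. We leave open two other restrictions of the problem.

**Open Problem 1.6.** *Does Theorem 1.1 hold with two values per item? Does it hold for a unit-demand buyer?*

### 1.1 Further Literature

The closest hardness result is that of Daskalakis et al. (2014), which needs only two values per item. Chen et al. (2018) prove #P-hardness for optimal deterministic mechanisms, and Liu et al. (2026) prove it for i.i.d. items. Chen et al. (2015) treat lottery pricing for a unit-demand buyer. All of these concern exact optimization. Strong NP-hardness is known for the best *partition* mechanism (Rubinstein, 2016), and inapproximability is known for combinatorial valuations (Collina and Weinberg, 2020). We know of no earlier result excluding an FPTAS in our setting.

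Lower bounds on description length are known for correlated values (Dughmi et al., 2014; Chawla et al., 2019). For independent values, particular languages have been studied, including additive menus (Babaioff et al., 2018) and symmetric menus (Kothari et al., 2019). The obstacle that we find is computational and not statistical: for values in $[0,1]$, $\mathrm{poly}(n,1/\varepsilon)$ samples suffice to learn a mechanism with additive loss $\varepsilon$ (Gonczarowski and Weinberg, 2018).

Several of our tools are borrowed. Perturbing an instance in which different prices tie is also central to Liu et al. (2026). Our revenue accounting is a simple case of virtual-value duality (Myerson, 1981; Cai et al., 2016). Section 3 uses the arithmetization of Lund et al. (1992), Shamir (1992) and Shen (1992), arranged as a sequence of polynomials as in Trevisan and Vadhan (2007). It encodes these polynomials by constraints resembling those of no-signaling proofs (Ito et al., 2009). Section 4 uses a simplified form of the proof system of Goldwasser et al. (2015). The main new ingredient is Theorem 2.1, which embeds such constraints in a product distribution.

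## 2 Linear Programs Inside Product Distributions

In this section we prove the theorem behind all of our lower bounds. It says that the seller can be made to solve any member of a broad family of exponentially large linear programs.

**Definition 2.1 (System; Assignment; Defect).** A *system* $\Sigma$ consists of:

- input bits $\sigma_1,\dots,\sigma_N$, with $N\ge1$;
- variables $X_1,\dots,X_m$, one of which is the *output* $X_{\rm out}$;
- a list of affine inequalities in $\sigma$ and $X$ with integer coefficients;
- a set $\mathcal P\subseteq[m]\times[N]$. If $(j,i)\in\mathcal P$, we say that $X_j$ is *blind* to $\sigma_i$.

Its size $|\Sigma|$ is its length with all numbers written in unary. An *assignment* is a function $X:\{0,1\}^N\to[0,1]^m$. The *violation* of an inequality $P\le P'$ is $\max\{P-P',0\}$, and $\mathrm{viol}(\sigma)$ is the sum of the violations at $(\sigma,X(\sigma))$. With $\sigma$ uniform, and $\sigma^{\oplus i}$ denoting $\sigma$ with bit $i$ flipped, the *value* and *defect* of $X$ are
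$$\mathrm{val}(X)=\mathbb E\,X_{\rm out}(\sigma),\qquad 
\mathrm{def}(X)=\mathbb E\Big[\mathrm{viol}(\sigma)+\sum_{(j,i)\in\mathcal P}\big|X_j(\sigma)-X_j(\sigma^{\oplus i})\big|\Big].$$
A *solution* is an assignment of defect zero.

A collection of rationals has *height* at most $s$ if it can be written over a common denominator, with the denominator and all numerators at most $s$ in absolute value. The height of $F$ is that of the values and probabilities of its marginals.

**Theorem 2.1.** *Given a system $\Sigma$ and an integer $\Lambda\ge1$, one can compute the following in time $\mathrm{poly}(|\Sigma|,\log\Lambda)$: a product distribution $F$ with at most six values per item, whose $\mathrm{poly}(|\Sigma|)$ items include the variables of $\Sigma$; rationals $A$ and $\eta\in(0,1]$; and an affine map $\sigma\mapsto v(\sigma)$ from $\{0,1\}^N$ to $\operatorname{supp}F$. Both $F$ and $\eta$ have height $\mathrm{poly}(|\Sigma|,\Lambda)$, and the following hold.*

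- *(a) Every solution $X$ satisfies $\mathrm{Rev}(F)\ge A+\eta\,(\mathrm{val}(X)-\frac18)$.*
- *(b) Consider any mechanism with revenue at least $\mathrm{Rev}(F)-\eta/100$. Let $X_j(\sigma)$ be the probability with which it allocates item $X_j$ to type $v(\sigma)$. Then*
$$\mathrm{Rev}(F)\le A+\eta\big(\mathrm{val}(X)-\Lambda\,\mathrm{def}(X)+\tfrac18\big).$$

Section 2.1 outlines the proof and Section 2.2 fixes notation. Sections 2.3–2.6 carry out its four steps, and Section 2.7 combines them.

### 2.1 Proof Overview

**Limitations of Existing Techniques.** Counting cannot show that mechanisms for product distributions need long descriptions, since $F$ itself is a short name for an optimal mechanism. The known #P-hardness proofs depend on exponentially small differences in revenue, which an approximation may ignore. There is also a basic obstacle to a gadget reduction. A product distribution describes each item separately, so it has no evident place to record which items should interact.

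We first allow ourselves to impose feasibility constraints on the allocation. We then show that rare high values can make an unconstrained seller obey these constraints voluntarily.

**Step 1: Write all inequalities as equations on four items.** Any list of inequalities can be expressed by equations of the forms $x_a+x_b+x_c+x_e=3$ and $x_e=1$. If the seller is subject to the corresponding upper bounds, deterministic item values push her to meet them with equality.

**Step 2: Enforce blindness through information rents.** Each input bit becomes an item with two equally likely values. We add rare buyer types who gain by misreporting $\sigma_i$ whenever $X_j$ depends on it. The seller must leave them this gain, so she pays for every failure of blindness.

**Step 3: Enforce feasibility through rare high values.** We add an item worth $M$ or $2M$ with equal probability, for a large $M$, and give each old item a rare value of order $M$. The seller can now offer the old items cheaply only together with the new one, at a price near $2M$. Even then, too generous an offer attracts the rare types. This limits the weighted sum of every few allocation probabilities, a constraint that we call a *cap*.

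**Step 4: Reduce all constraints to three caps, and remove those.** A cap applies to all small sets of items, whereas Step 1 constrains only selected sets. We give the items integer names so that the selected sets are exactly those whose names sum to zero. Three caps suffice to test this condition inside Step 3. Three further applications of Step 3 remove these caps.

### 2.2 Preliminaries

For a vector $x$ and a set $S$, we write $x(S)=\sum_{i\in S}x_i$. We write $x_S$ for the vector that agrees with $x$ on $S$ and is zero elsewhere, and $|x|$ for the sum of all coordinates. The $i$th unit vector is $\mathbf e_i$.

**Definition 2.2 (Constraint; Mechanism; Loss).** A *constraint* is a nonempty polytope $Q\subseteq[0,1]^n$ such that $0\le x'\le x\in Q$ implies $x'\in Q$. A *mechanism for $(F,Q)$* assigns to each $v\in\operatorname{supp}F$ an allocation $x(v)\in Q$ and a payment $p(v)\in\mathbb R$. The utilities $u(v)=v\cdot x(v)-p(v)$ must satisfy, for all types $v,v'$,
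$$u(v)\ge0\quad\text{(IR)},\qquad u(v)\ge u(v')+(v-v')\cdot x(v')\quad\text{(IC)}.$$
The maximum of $\mathbb E\,p(v)$ is $\mathrm{Rev}(F,Q)$, so that $\mathrm{Rev}(F)=\mathrm{Rev}(F,[0,1]^n)$. The *loss* of a mechanism is $\mathrm{Rev}(F,Q)$ minus its revenue.

A finite menu of allocations from $Q$ and prices defines a mechanism: each type takes a best entry, with ties broken as we specify. Menus always include the null entry, which gives nothing and costs nothing. Some optimal mechanism has nonnegative payments, since deleting the entries with negative prices lowers no payment.

### 2.3 Equations on Four Items

**Definition 2.3 (Frame).** A *frame* on $[n]$ consists of a set $U\subseteq[n]$ and a family $\mathcal E$ of $4$-element sets, called *edges*. The edges cover $[n]$, and each edge has an element that lies in no other edge. We set
$$\mathrm{res}(x)=\sum_{e\in U}|1-x_e|+\sum_{S\in\mathcal E}|3-x(S)|,\qquad Q_{\mathcal E}=\{x\in[0,1]^n: x(S)\le3\text{ for all }S\in\mathcal E\}.$$

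**Lemma 2.2.** *Given integer affine inequalities in $m'$ variables, of total unary size $s\ge m'$, one can construct in time $\mathrm{poly}(s)$ a frame on some $[n]\supseteq[m']$ and a number $K=\mathrm{poly}(s)$ such that:*

- *(a) every point of $[0,1]^{m'}$ that satisfies the inequalities extends to some $x\in[0,1]^n$ with $\mathrm{res}(x)=0$;*
- *(b) at every $x\in[0,1]^n$, the sum of the violations is at most $K\cdot\mathrm{res}(x)$.*

*Proof.* We express $a+b+c=2$, for distinct variables, by the edge $\{a,b,c,e\}$ with a fresh $e\in U$. We obtain a fresh complement $\bar a=1-a$ from $a+\bar a+e'=2$, with a fresh $e'\in U$. We express an addition $a+b=c$ by $\bar a+\bar b+c=2$, using two fresh complements even if $a$ and $b$ are the same variable. Longer sums are chains of additions.

Represent the constant $1$ by a variable in $U$. Rewrite each inequality as $\sum a\le\sum b$, where both sides are sums of variables with repetitions. Add two copies of the constant to both sides, and let $J\ge2$ bound the number of terms on any side. For each original variable $a$, and for the constant, introduce $a^\circ$ and require that $J$ copies of $a^\circ$ sum to $a$. Replace each inequality by $\sum a^\circ+\zeta=\sum b^\circ$, with a fresh slack variable $\zeta$.

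For (a), set $a^\circ=a/J$. All partial sums and slacks then lie in $[0,1]$. For (b), the expression $\sum a+J\zeta-\sum b$ is a linear combination of the expressions $1-x_e$ and $3-x(S)$, with coefficients of size $\mathrm{poly}(s)$. Since $\zeta\ge0$, and the constant variable is within $\mathrm{res}(x)$ of $1$, the bound follows. ∎

### 2.4 Blindness from Information Rents

We next prove Theorem 2.1 for a seller who is confined to $Q_{\mathcal E}$.

**Lemma 2.3.** *Given $\Sigma$ and $\Lambda$, one can compute a frame together with $F,A,\eta,v(\cdot)$, obeying the bounds on time, items and height of Theorem 2.1, such that $F$ has at most two values per item and:*

- *(a) $\mathrm{Rev}(F,Q_{\mathcal E})\ge A+\eta(\mathrm{val}(X)-\frac1{100})$ for every solution $X$;*
- *(b) every mechanism for $(F,Q_{\mathcal E})$ earns at most $A+\eta(\mathrm{val}(X)-\Lambda\,\mathrm{def}(X)+\frac1{100})$, where $X(\sigma)$ is its allocation of the variables of $\Sigma$ to $v(\sigma)$.*

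*Proof.* **Construction.** Add variables $\alpha_1,\dots,\alpha_N$, intended as copies of the input bits. For each $(j,i)\in\mathcal P$ create two *probes*, $(j,i,+)$ and $(j,i,-)$, with affine forms
$$\ell_{(j,i,+)}(\alpha,X)=\frac1N\Big(X_j+\sum_{i'\ne i}\alpha_{i'}\Big),\qquad \ell_{(j,i,-)}(\alpha,X)=\frac1N\Big(1-X_j+\sum_{i'\ne i}\alpha_{i'}\Big).$$
Add a variable $s_d$ for each probe $d$. Apply Lemma 2.2 to the inequalities $Ns_d\ge N\ell_d(\alpha,X)$, together with those of $\Sigma$ with $\alpha$ in place of $\sigma$. The elements of the resulting frame are the items.

On $Q_{\mathcal E}$ we have $\mathrm{res}(x)=C-b\cdot x$, where $C=|U|+3|\mathcal E|$ and $b$ is a vector of positive integers. For an allocation $x$, whose coordinates include $\alpha$ and $X$, put
$$\mathrm{err}(\sigma,x)=\mathrm{res}(x)+\sum_i|\alpha_i-\sigma_i|.$$
After enlarging $K$ by a polynomial factor, the total violation of all our inequalities, with $\sigma$ put back in place of $\alpha$, is at most $K\cdot\mathrm{err}(\sigma,x)$.

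Let $\pi>0$ be small, and set $\eta=\pi/(2N\Lambda)$ and $A=C+N/2+\pi|\mathcal P|$. Define the nonnegative vector
$$v(\sigma)=b+\sum_i(2\sigma_i-1)\,\mathbf e_{\alpha_i}+\eta\,\mathbf e_{X_{\rm out}}.$$
For every $x\in Q_{\mathcal E}$,
$$v(\sigma)\cdot x=C+|\sigma|+\eta X_{\rm out}-\mathrm{err}(\sigma,x).\tag{1}$$
To sample from $F$, take $v(\sigma)$ for a uniform $\sigma$, and independently raise the value of each $s_d$ by $1$ with probability $\pi$. This is a product distribution with at most two values per item. Write $v(\sigma,d)=v(\sigma)+\mathbf e_{s_d}$.

In this proof, $O(\cdot)$ hides factors polynomial in $|\Sigma|$ and independent of $\pi$ and $\Lambda$. All values are $O(1)$. Probe $d$ alone is raised with probability $\pi-O(\pi^2)$. Two or more probes are raised with probability $O(\pi^2)$.

For any assignment $X$, write $g_d(\sigma)=\ell_d(\sigma,X(\sigma))\in[0,1]$. The terms involving $X_j$ cancel between the two probes of a pair, so
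$$\mathbb E\big[g_{(j,i,+)}(\sigma)+g_{(j,i,-)}(\sigma)\big]=1.\tag{2}$$

**Part (a).** Let $X$ be a solution. Each $g_{(j,i,\pm)}$ is nondecreasing in $\sigma$. Indeed, raising bit $i$ changes nothing, while raising another bit adds $1$ to the sum and changes $X_j$ by at most $1$.

For every $\tau\in\{0,1\}^N$, extend the point $\alpha=\tau$, $X=X(\tau)$, $s_d=g_d(\tau)$ to an allocation $x^\tau$ with zero residual. For each $d$, let $x^{\tau,d}$ be such an extension after changing this one $s_d$ to $1$. Offer $x^\tau$ at price $C+|\tau|+\eta X_{\rm out}(\tau)$, and offer $x^{\tau,d}$ at that price plus $1-g_d(\tau)$.

View bit strings as sets. By (1), type $v(\sigma)$ gets utility $-2|\tau\setminus\sigma|$ from $x^\tau$, and no more from any $x^{\tau,d}$. We let it take $x^\sigma$.

Type $v(\sigma,d)$ gets utility $g_d(\tau)-2|\tau\setminus\sigma|$ from both $x^\tau$ and $x^{\tau,d}$, and no more from any $x^{\tau,d'}$. This is negative unless $\tau\le\sigma$, in which case it is at most $g_d(\sigma)$. We let this type take $x^{\sigma,d}$.

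All prices are nonnegative. By (2), the revenue is at least $A+\eta\,\mathrm{val}(X)-O(\pi^2)$.

**Part (b).** Fix a mechanism, and let $\mathrm{err}(\sigma)$ be the error of its allocation to $v(\sigma)$. By (1) and IR, type $v(\sigma)$ pays at most $C+|\sigma|+\eta X_{\rm out}(\sigma)-\mathrm{err}(\sigma)$. Type $v(\sigma,d)$ pays at most $C+|\sigma|+\eta+1$ minus its utility.

If $\tau\le\sigma$, then $v(\sigma,d)-v(\tau)\ge\mathbf e_{s_d}$. By IC and IR, the utility of $v(\sigma,d)$ is therefore at least the allocation of $s_d$ to $v(\tau)$. This in turn is at least $g_d(\tau)-K\,\mathrm{err}(\tau)$.

For $d=(j,i,\pm)$, use this bound with $\tau=\sigma$, and also with $\tau=\sigma^{\oplus i}$ when $\sigma_i=1$. The second choice increases $g_d$ by $|X_j(\sigma)-X_j(\sigma^{\oplus i})|/N$ for one of the two signs. By (2), the resulting lower bounds on the two utilities have expected sum at least
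$$1+\frac1{2N}\,\mathbb E\big|X_j(\sigma)-X_j(\sigma^{\oplus i})\big|-4K\,\mathbb E\,\mathrm{err}(\sigma).$$
Since $\eta\le\pi$, the revenue is at most
$$A+\eta\,\mathrm{val}(X)-(1-O(\pi))\,\mathbb E\,\mathrm{err}(\sigma)-\frac{\pi}{2N}\sum_{(j,i)\in\mathcal P}\mathbb E\big|X_j(\sigma)-X_j(\sigma^{\oplus i})\big|+O(\pi^2).$$
For small $\pi$, the factor $1-O(\pi)$ is at least $K\pi/(2N)$. The two subtracted terms then total at least $\frac{\pi}{2N}\mathrm{def}(X)=\eta\Lambda\,\mathrm{def}(X)$.

Finally, take $1/\pi$ to be an integer of size $\mathrm{poly}(|\Sigma|,\Lambda)$, large enough that both $O(\pi^2)$ terms are at most $\eta/100$. ∎

### 2.5 Feasibility from Rare High Values

This is the central step. It replaces one constraint by another, at the cost of two more items and one more value for each old item.

**Definition 2.4 (Simulation).** Let $G$ have the items of $F$ and two more. Suppose that there is a fixed pair of values $\bar v$ with $(v,\bar v)\in\operatorname{supp}G$ for all $v\in\operatorname{supp}F$. We say that $(G,R)$ *$\varepsilon$-simulates* $(F,Q)$ with *offset* $A$ if:

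- **(S1)** $\big|2(\mathrm{Rev}(G,R)-A)-\mathrm{Rev}(F,Q)\big|\le\varepsilon$.
- **(S2)** For every mechanism for $(G,R)$ with loss $\theta\le1$, there is a mechanism for $(F,Q)$ with loss at most $2\theta+\varepsilon$, whose allocation of each item to each $v$ is within $\varepsilon$ of the former's allocation of that item to $(v,\bar v)$.

**Definition 2.5 (Enforcement).** Let $Q\subseteq[0,1]^n$ and $R\subseteq[0,1]^{n+2}$ be constraints, and write points of $R$ as $(x,y,z)$. Fix $t\in\mathbb R^n_{>0}$, $\gamma\in[0,1]$, $k\in\{4,5\}$ and $L\ge n$. Call $S\subseteq[n]$ *small* if $|S|\le k$, and define
$$D(S)=\max_Q\,t_S\cdot x,\qquad V_1(S)=\max_R\,(t_S\cdot x+\gamma z),\qquad V_2(S)=\max_R\,(t_S\cdot x+2y+\gamma z).$$
We say that $R$ *enforces* $Q$ if $t_i\le L$ and $D(\{i\})\ge1/L$ for all $i$, and the following hold.

- **(E1)** There is $z^*$ with $Q\times\{(1,z^*)\}\subseteq R$. For each small $S$, there are a vector $x^S$ supported on $S$ and a number $z^S$ such that $(x^S,D(S),z^S)$ and $(x^S,1,z^*)$ lie in $R$ and attain $V_1(S)$ and $V_2(S)$, respectively.
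- **(E2)** $D(S)-D(T)\le t_{S\setminus T}\cdot x^S$ for all small $S$ and $T$.
- **(E3)** Let $\kappa>0$ and $(x,y,z)\in R$. Suppose that for each small $S$, some $(x',y',z')\in R$ satisfies $t_S\cdot x'+\gamma z'\ge V_1(S)-\kappa$ and $t_S\cdot x\le y'+\kappa$. Then $x/(1+L\kappa)\in Q$.

Here is how to read these conditions. Item $y$ will be worth $M$ or $2M$, so its virtual value is $0$ or $2M$. Then $MV_1(S)$ and $MV_2(S)$ are the optimal virtual welfares in the two cases, when the items of $S$ have rare high values. A buyer who values $y$ at $2M$ can be left a rent of $My'$ at no cost, provided that her counterpart who values it at $M$ can be sold $y'$ units of it. Conditions (E1) and (E2) say that these free rents suffice for offering any point of $Q$. Condition (E3) says that they suffice for nothing more.

**Lemma 2.4.** *Suppose that $R$ enforces $Q$, and that $|v|\le L$ on $\operatorname{supp}F$. For $\rho\in(0,1)$, let $M=\rho^{-2k-1}$ and define a product distribution $G$ as follows.*

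- *Item $i\in[n]$ has value $Mt_i$ with probability $\rho^2$, and is otherwise drawn from $F_i$.*
- *Item $y$ has value $M$ or $2M$, with probability $1/2$ each.*
- *Item $z$ has value $\gamma M$.*

*There is an absolute constant $c_0$ such that, whenever $\varepsilon\le1$ and $\rho\le\varepsilon/(2L)^{c_0}$, the pair $(G,R)$ $\varepsilon$-simulates $(F,Q)$ with $\bar v=(2M,\gamma M)$ and offset*
$$A=\frac M2\sum_{S\text{ small}}\rho^{2|S|}(1-\rho^2)^{n-|S|}\big(V_1(S)+V_2(S)\big).$$

*Proof.* Here $O(\cdot)$ hides fixed polynomials in $L$. We use two sublemmas, which are proved immediately after this proof.

**Sublemma 2.4.1.** $\mathrm{Rev}(G,R)\ge A+\frac12(1-2\rho)(1-\rho^2)^n\,\mathrm{Rev}(F,Q)$.

**Sublemma 2.4.2.** *If a mechanism for $(G,R)$ has revenue $r\ge A-1$, then some mechanism for $(F,Q)$ has revenue at least $2(r-A)-O(\rho)$. Its allocation to each $v$ is within $O(\rho)$, on each item of $F$, of the former's allocation to $(v,\bar v)$.*

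By the first sublemma, a mechanism with loss $\theta\le1$ has revenue at least $A-1$. As $\mathrm{Rev}(F,Q)\le L$, its revenue is also at least $A+\frac12\mathrm{Rev}(F,Q)-\theta-O(\rho)$. The second sublemma now gives (S2). The first sublemma is one side of (S1), and the second, applied to an optimal mechanism, is the other. ∎

For both proofs, denote a type of $G$ by $(a,w)$, where $aM$ is the value of $y$ and $w$ lists the values of the first $n$ items. Let $S(w)$ be the set of items that have their rare value. Note that $t_i\ge D(\{i\})\ge1/L$ and $\rho M\ge L^2$. Hence $w_i\le\rho Mt_i$ for $i\notin S(w)$, and $L\le\rho MD(T)$ for every nonempty $T$. Conditioned on $S(w)=\emptyset$, the vector $w$ has distribution $F$.

*Proof of Sublemma 2.4.1.* Let $(x(\cdot),p(\cdot))$ be optimal for $(F,Q)$, with $p\ge0$. Put $\tilde D=(1-\rho)D$ and $\Gamma(w,S)=(Mt-w)\cdot x^S$. Offer the following entries, for all small $S$ and all $v\in\operatorname{supp}F$. By (E1), they are feasible, $\tilde D(S)\le1$, and all prices are nonnegative.

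| Entry | Allocation | Price | Utility of $(a,w)$ |
|---|---|---|---|
| $\mathrm{low}(S)$ | $(x^S,\tilde D(S),z^S)$ | $M(V_1(S)+\tilde D(S))$ | $(a-1)M\tilde D(S)-\Gamma(w,S)$ |
| $\mathrm{high}(S)$ | $(x^S,1,z^*)$ | $M(V_2(S)-\tilde D(S))$ | $(a-2)M+M\tilde D(S)-\Gamma(w,S)$ |
| $\mathrm{old}(v)$ | $((1-2\rho)x(v),1,z^*)$ | $MV_2(\emptyset)+(1-2\rho)p(v)$ | $(a-2)M+(1-2\rho)(w\cdot x(v)-p(v))$ |

Suppose that $T=S(w)$ is small. Then $\Gamma(w,T)=0$, and by (E2),
$$\Gamma(w,S)\ge(1-\rho)M\,t_{S\setminus T}\cdot x^S\ge M\max\{0,\tilde D(S)-\tilde D(T)\}.\tag{3}$$
If $T\ne\emptyset$, then also
$$(1-2\rho)(w\cdot x(v)-p(v))\le(1-2\rho)MD(T)+L\le M\tilde D(T).\tag{4}$$
If $T=\emptyset$, the left side of (4) is at most $L\le M$. We can now identify a best entry for each type.

- Type $(1,w)$ gets utility at most $0$ from every entry, and exactly $0$ from $\mathrm{low}(T)$.
- Type $(2,w)$ with $T\ne\emptyset$ gets at most $M\tilde D(T)$ from every entry, and exactly this from $\mathrm{high}(T)$.
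- Type $(2,w)$ with $T=\emptyset$ gets at most $0$ from the low and high entries, by (3). By IC and IR of the original mechanism, $\mathrm{old}(w)$ is a best entry.

With these choices, the payments of $(1,w)$ and $(2,w)$ sum to $M(V_1(T)+V_2(T))$, plus $(1-2\rho)p(w)$ if $T=\emptyset$. All remaining types pay nonnegative amounts. Taking expectations proves the claim. ∎

*Proof of Sublemma 2.4.2.* Write $(x_a(w),y_a(w),z_a(w))$, $p_a(w)$ and $u_a(w)$ for the allocation, payment and utility of type $(a,w)$. Suppressing the argument $w$, we have the identity
$$p_1+p_2=(w\cdot x_1+\gamma Mz_1)+(w\cdot x_2+2My_2+\gamma Mz_2)-u_1-(u_2-My_1).\tag{5}$$
For small $S=S(w)$, define
$$\lambda(w)=\big(V_1(S)-t_S\cdot x_1-\gamma z_1\big)+\frac{u_1}M+\Big(\frac{u_2}M-y_1\Big).$$
All three terms are nonnegative, the last because IC gives $u_2\ge u_1+My_1$. Since $w\cdot x\le Mt_S\cdot x+L$, identity (5) yields
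$$p_1+p_2\le M\big(V_1(S)+V_2(S)\big)+2L-M\lambda(w).\tag{6}$$
The set $S(w)$ fails to be small with probability at most $(n\rho^2)^{k+1}$. Such types pay at most $O(M)$, so they contribute at most $O(\rho)$ to the revenue.

*Rare types are served almost optimally.* By (6) and $r\ge A-1$,
$$\mathbb E\big[\lambda(w)\cdot\mathbf 1\{S(w)\text{ is small}\}\big]\le2(L+2)/M.$$
Each small set occurs with probability at least $\rho^{2k}/2$. So for each small $S$ there is a type vector $w^S$ with $S(w^S)=S$ and $\lambda(w^S)\le4(L+2)\rho$. Put $\kappa=4(L+2)\rho+L/M=O(\rho)$.

*This restricts the ordinary types.* Let $v\in\operatorname{supp}F$. By IC for $(a,w^S)$ against $(a,v)$, and IR,
$$u_a(w^S)\ge M\,t_S\cdot x_a(v)-L.$$
Comparing with the last two terms of $\lambda(w^S)$ gives
$$t_S\cdot x_1(v)\le\kappa,\qquad t_S\cdot x_2(v)\le y_1(w^S)+\kappa.\tag{7}$$
The first term of $\lambda(w^S)$ is also at most $\kappa$. So the allocations of the types $(1,w^S)$ meet the hypothesis of (E3), and $x_2(v)/(1+L\kappa)\in Q$.

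The first inequality in (7), for singletons, shows that every coordinate of $x_1(v)$ is at most $L\kappa$. Thus $v\cdot x_1(v)\le L^2\kappa$. Let $\mu$ be the minimum of $u_2$ over $\operatorname{supp}F$. Applying IC to a type that attains this minimum, against $(1,v)$ and against $(2,v)$, we obtain
$$My_1(v)\le\mu+L^2\kappa,\qquad 0\le u_2(v)-\mu\le L.\tag{8}$$

*The decoded mechanism.* Define
$$x'(v)=\frac{x_2(v)}{1+L\kappa},\qquad p'(v)=\frac{v\cdot x_2(v)-u_2(v)+\mu}{1+L\kappa}.$$
Its utilities are $(u_2(v)-\mu)/(1+L\kappa)\ge0$, and it inherits IC from the types $(2,v)$. So it is a mechanism for $(F,Q)$, and its allocations are within $L\kappa$ of $x_2$. By (8), $|p'|\le L$. By (5) and (8),
$$p_1(v)+p_2(v)\le M\big(V_1(\emptyset)+V_2(\emptyset)\big)+(1+L\kappa)p'(v)+2L^2\kappa.$$
Use this bound when $S(w)=\emptyset$. Use (6) for the other small sets, whose total probability is at most $n\rho^2$. The result is $r\le A+\frac12\mathbb E\,p'(v)+O(\rho)$. ∎

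### 2.6 From a Frame to Three Caps to None

**Definition 2.6 (Cap).** For a nonnegative weight vector $t$, let $\mathrm{Cap}(t)$ be the set of points $x$ of the unit cube such that $t_S\cdot x\le1$ whenever $|S|\le5$.

**Lemma 2.5.** *Given a frame on $[n]$, one can compute in polynomial time three caps, with weights of height $\mathrm{poly}(n)$, whose intersection enforces $Q_{\mathcal E}$. The parameters are $t_i=\gamma=1/c$, $k=4$ and $L=c^2$, for an integer $c=\mathrm{poly}(n)$.*

*Proof.* We first find integer names $a_1,\dots,a_n$ such that a $4$-element set $S$ has $a(S)=0$ exactly when it is an edge. In each edge, mark one element that lies in no other edge. Define its name as minus the sum of the other three names. Then every $a(S)$ is a linear form in the unmarked names.

If $S$ has $j$ marked elements, the coefficients of this form sum to $4-4j$. So it vanishes identically only if $j=1$, and then only if $S$ is the edge of its marked element. Choose the unmarked names one at a time from $[n^4+1]$. Each of the at most $n^4$ nonzero forms forbids at most one value for its last variable, so we can keep them all nonzero. All names then satisfy $|a_i|\le H$, where $H=3(n^4+1)$.

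Let $c=16H$, and let $R$ consist of the points $(x,y,z)\in[0,1]^{n+2}$ with
$$y+z\le1+\frac3c,\qquad cz+\sum_{i\in S}(3H+a_i)x_i\le c+12H,\qquad cz+\sum_{i\in S}(3H-a_i)x_i\le c+12H,$$
for all $S\subseteq[n]$ with $|S|\le4$. After division by the right-hand sides, these are three caps. Indeed, a cap also restricts five $x$-coordinates taken without $z$, but that restriction holds automatically because $20H\le c+12H$.

For small $S$, we have $D(S)=3/c$ if $S$ is an edge, and $D(S)=|S|/c$ otherwise. Let $x^S$ be the indicator vector of $S$, and let $z^*=3/c$. Let $z^S=1-|a(S)|/c$ if $|S|=4$, and $z^S=1$ otherwise.

*(E1).* Every $(x,1,z^*)$ with $x\in[0,1]^n$ lies in $R$, since $3+16H\le c+12H$. The point $(x^S,1,z^*)$ maximizes each term on the right side of
$$t_S\cdot x+2y+\gamma z=x(S)/c+(2-1/c)\,y+(y+z)/c,$$
so it attains $V_2(S)$.

The point $(x^S,D(S),z^S)$ satisfies the last two caps by the choice of $z^S$. It satisfies the first because $D(S)=4/c$ only when $|S|=4$ and $a(S)\ne0$, in which case $z^S\le1-1/c$. It clearly attains $V_1(S)$ if $|S|\le3$. If $|S|=4$, the cap whose sign agrees with that of $a(S)$ implies, throughout $R$,
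$$cz\le c-|a(S)|+4H\,(4-x(S)).$$
That is, $z\le z^S+\frac14(4-x(S))$. Hence $x(S)+z\le4+z^S$, as required.

*(E2).* If $S\subseteq T$, then $D(S)\le D(T)$. Otherwise $|S\cap T|\le3$, so $D(T)\ge|S\cap T|/c$, while $D(S)\le|S|/c$.

*(E3).* Let $S$ be an edge, so that $V_1(S)=5/c$. The hypothesis gives $x'(S)+z'\ge5-c\kappa$. Hence $z'\ge1-c\kappa$, and the first cap gives $y'\le3/c+c\kappa$. Therefore $x(S)\le c(y'+\kappa)\le3(1+c^2\kappa)$. ∎

**Lemma 2.6.** *Let $Q'$ be $[0,1]^n$ or an intersection of at most two caps, and let $t>0$. Then $Q'\times[0,1]^2$ enforces $Q=Q'\cap\mathrm{Cap}(t)$. The parameters are $t$, $\gamma=0$, $k=5$, and an $L$ that is polynomial in $n$ and in the height of all the weights.*

*Proof.* Let $V(S)=\max_{Q'}t_S\cdot x$, attained at some $x^S$ supported on $S$. Then $V_1=V$ and $V_2=V+2$. Scaling $x^S$ down shows that $D(S)=\min\{1,V(S)\}$ for small $S$. This gives the bound on $D(\{i\})$, and (E1) holds with $z^S=z^*=0$.

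For (E2), there is nothing to prove if $D(T)=1$. Otherwise,
$$D(S)-D(T)\le V(S)-V(T)\le t_S\cdot x^S-t_T\cdot x^S=t_{S\setminus T}\cdot x^S.$$
For (E3), the hypothesis gives $x\in Q'$ and $t_S\cdot x\le1+\kappa$ for all small $S$. ∎

**Remark 2.1.** Zero weights cause no difficulty. Add a small $\beta>0$ to every coordinate of $t$. The new constraint is contained in $Q$ and contains $Q/(1+5\beta)$. Scaling allocations and payments shows that the optimal revenue falls by at most $5\beta\max_v|v|$. If this is at most $\varepsilon/2$, then an $\varepsilon/2$-simulation of the modified pair is an $\varepsilon$-simulation of $(F,Q)$.

### 2.7 Connecting the Dots

*Proof of Theorem 2.1.* Lemma 2.3 gives a pair $(F^{(0)},Q^{(0)})$ and numbers $A_0$ and $\eta_0$. Let $\eta=\eta_0/16$, and let $\varepsilon>0$ be chosen below.

Apply Lemma 2.4 four times, enlarging $L$ as needed to bound the values. The first application uses Lemma 2.5 and leaves three caps. Each of the other three uses Lemma 2.6 and Remark 2.1 to remove one cap, and the remaining caps give the two new items weight zero. We obtain pairs $(F^{(j)},Q^{(j)})$ for $j=1,\dots,4$, each of which $\varepsilon$-simulates its predecessor with some offset $A_j$. The constraint $Q^{(4)}$ is the whole cube.

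Set $F=F^{(4)}$. Every item has at most $2+4=6$ values. Obtain $v(\sigma)$ by appending the four pairs $\bar v$ to the type given by Lemma 2.3.

At each application, take $1/\rho$ and $1/\beta$ to be integers polynomial in the number of items, the previous height, and $1/\varepsilon$. The new height is polynomial in the same quantities. As there are only four applications, $F$ has height $\mathrm{poly}(|\Sigma|,\Lambda,1/\varepsilon)$. Each offset is computed by solving polynomially many linear programs of polynomial size. The running time is therefore $\mathrm{poly}(|\Sigma|,\log\Lambda,\log(1/\varepsilon))$.

Let $A=\sum_{j=0}^4 2^{j-4}A_j$. By (S1),
$$\Big|\mathrm{Rev}(F)-A-\tfrac1{16}\big(\mathrm{Rev}(F^{(0)},Q^{(0)})-A_0\big)\Big|\le\varepsilon.\tag{9}$$
Together with Lemma 2.3(a), this proves (a) once $\varepsilon\le\eta/100$.

For (b), apply (S2) four times. All intermediate losses are at most $1$. We obtain a mechanism for $(F^{(0)},Q^{(0)})$ with loss at most $\eta_0/100+15\varepsilon$, whose assignment $X'$ is everywhere within $4\varepsilon$ of $X$. By Lemma 2.3(b) and (9),
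$$\mathrm{Rev}(F)\le A+\eta\big(\mathrm{val}(X')-\Lambda\,\mathrm{def}(X')+\tfrac2{100}\big)+2\varepsilon.$$
Replacing $X'$ by $X$ changes the value and the defect by at most $\varepsilon\cdot\mathrm{poly}(|\Sigma|)$. So (b) holds for a suitable $\varepsilon=\eta/(\Lambda\cdot\mathrm{poly}(|\Sigma|))$. ∎

## 3 Lower Bounds for Near-Optimal Revenue

In this section we prove Theorems 1.1 and 1.2. We need a system whose approximate solutions all evaluate a given quantified formula. Encoding the formula directly would let errors double at each quantifier. Instead, as in an interactive proof, the assignment supplies a low-degree polynomial at each step. Blindness makes it choose that polynomial without seeing the point at which it is checked.

**Lemma 3.1.** *Given a quantified Boolean formula $\Phi$ with $h\ge0$ free variables, one can construct in polynomial time a field $\mathbb F$ of characteristic two with $|\mathbb F|>h+1$, an integer $K=\mathrm{poly}(|\Phi|)$, and a system $\Sigma$ as follows. The input bits encode a point $r\in\mathbb F^\nu$, for some $\nu\ge h$. The variables include $Z_c$ for $c\in\mathbb F$, and $Z_1$ is the output. Let $f(r)$ be the multilinear extension of $\Phi$, evaluated at $(r_1,\dots,r_h)$. Then:*

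- *(a) some solution has $Z_c=\mathbf 1\{c=f(r)\}$ for all $c$ and $r$;*
- *(b) every assignment $X$ satisfies $\mathbb E\sum_c\big|Z_c-\mathbf 1\{c=f(r)\}\big|\le K\,\mathrm{def}(X)$.*

*Proof.* **The polynomials.** By adding innermost existential variables, we may assume that $\Phi$ is prenex and that its matrix is a CNF with at most three literals per clause and three occurrences per variable. (For the latter, give each occurrence its own copy of the variable, and join the original and its copies in a cycle of implications.) Let $\nu$ be the number of variables, with the free ones listed first.

Start from $f_0=1$, and multiply by the clauses one at a time. A clause is written as $1-\prod(1-\text{literal})$, with literals $r_i$ or $1-r_i$. We then apply operators that act on one coordinate $i$. If $g$ is the current polynomial viewed as a polynomial in $r_i$, the next polynomial is one of
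$$r_i\,g(1)+(1-r_i)\,g(0),\qquad g(0)g(1),\qquad 1-(1-g(0))(1-g(1)).$$
These are linearization, universal quantification and existential quantification. We write the result as $\mathrm{op}(g,r_i)$.

First linearize every coordinate. Then process the quantifiers from the inside out, linearizing every coordinate after each one. This gives polynomials $f_0,\dots,f_J$, where $J=\mathrm{poly}(|\Phi|)$ and $f_J=f$. Each has degree at most three in each coordinate. Let $q=|\mathbb F|$ be the least power of two that is at least $\max\{6J,h+2\}$.

**The system.** We can impose an inequality $P\le P'$ *on condition* that certain input bits match a pattern, by adding the number of mismatches to $P'$. This number is affine in $\sigma$. If the condition fails, the new inequality holds whenever $P\le1$ and $P'\ge0$.

For $0\le j\le J$ and $c\in\mathbb F$, introduce a variable $X_{j,c}$, and let $Z_c=X_{J,c}$. Require $X_{0,1}=1$, and $\sum_cX_{j,c}=1$ for each $j$.

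Suppose that step $j$ multiplies by a clause. For each setting of the at most three coordinates in the clause, let $\lambda$ be the value of the clause. On condition of that setting, require $X_{j-1,c}\le X_{j,\lambda c}$ for all $c$.

Suppose that step $j$ applies an operator to coordinate $i$. Introduce a variable $Y_{j,g}$ for each univariate polynomial $g$ of degree at most three, blind to the bits of $r_i$. Require $\sum_gY_{j,g}=1$. For each $a\in\mathbb F$, on condition that $r_i=a$, require
$$Y_{j,g}\le X_{j,\mathrm{op}(g,a)}\ \text{ for all }g,\qquad X_{j-1,c}\le\sum_{g:\,g(a)=c}Y_{j,g}\ \text{ for all }c.\tag{10}$$
There are only $q^4$ such polynomials, so the system has polynomial size.

**Part (a).** Let $g^*$ be the restriction of $f_{j-1}$ to the line through $r$ in direction $i$. It does not depend on $r_i$. Setting $X_{j,c}=\mathbf 1\{c=f_j(r)\}$ and $Y_{j,g}=\mathbf 1\{g=g^*\}$ gives a solution.

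**Part (b).** Let $\Delta=\mathrm{def}(X)$ and $e_j=1-\mathbb E\,X_{j,f_j(r)}(r)$. Then $e_0\le\Delta$, and a clause step gives $e_j\le e_{j-1}+\Delta$.

For an operator step, put $y=\mathbb E\,Y_{j,g^*}(r)$. The first inequality of (10) gives $e_j\le1-y+\Delta$. Let $r'$ be $r$ with coordinate $i$ resampled. Resampling its bits one at a time shows that $\mathbb E\sum_g|Y_{j,g}(r)-Y_{j,g}(r')|\le\Delta$.

Now $r_i$ is uniform and independent of $r'$, which determines $g^*$. A polynomial $g\ne g^*$ agrees with $g^*$ at no more than three points. The second inequality of (10) therefore gives
$$1-e_{j-1}\le\mathbb E\sum_g\mathbf 1\{g(r_i)=g^*(r_i)\}\,Y_{j,g}(r')+2\Delta\le y+\frac3q(1+\Delta-y)+2\Delta.$$
Hence $(1-3/q)(1-y)\le e_{j-1}+3\Delta$.

For both kinds of step we conclude that $e_j\le(e_{j-1}+4\Delta)/(1-3/q)$. Since $(1-3/q)^J\ge1/2$, we get $e_J\le10J\Delta$. The expectation in (b) is at most $2e_J+\Delta$, so $K=21J$ works. ∎

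**Remark 3.1 (Padding).** When $\Lambda$ is polynomial, the distribution of Theorem 2.1 can be made plain. Let $s$ be a polynomial bound on its number of items and on the heights of $F$ and $\eta$, so that $\mathrm{Rev}(F)\le s^2$. Add items of value zero until their total number $n$ is a multiple of the common denominator and satisfies $n^{-\delta}\le\eta/(100s^2)$. Then $n^{-\delta}\mathrm{Rev}(F)\le\eta/100$, so Theorem 2.1(b) applies to every $n^{-\delta}$-optimal mechanism. Finally, multiply all values, $A$ and $\eta$ by the common denominator.

*Proof of Theorem 1.1.* Deciding the truth of a closed quantified formula $\Phi$ is PSPACE-complete (Stockmeyer and Meyer, 1973). Apply Lemma 3.1, then Theorem 2.1 with $\Lambda=K$, and then Remark 3.1. Let $B=A+7\eta/8$.

If $\Phi$ is true, some solution has value $1$, so $\mathrm{Rev}(F)\ge B$. If $\Phi$ is false, every assignment has $\mathrm{val}(X)\le K\,\mathrm{def}(X)$, so $\mathrm{Rev}(F)\le A+\eta/8$. In that case $B\ge\mathrm{Rev}(F)+3\eta/4\ge(1+75n^{-\delta})\mathrm{Rev}(F)$, which implies $\mathrm{Rev}(F)<(1-n^{-\delta})B$.

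For membership in PSPACE, use Theorem 1.3 with $\varepsilon=1/n$, and accept if the resulting revenue is at least $(1-1/n)B$. ∎

*Proof of Theorem 1.2.* The standard proof of PSPACE-completeness gives, in time $\mathrm{poly}(h)$, a quantified formula with $h$ free variables that is true exactly on $\mathcal L\cap\{0,1\}^h$. Construct $F^h$ from it as above, with $\Lambda=8K(h+1)$.

Let $X$ be the assignment of any $n^{-\delta}$-optimal mechanism. Since a solution exists, the two parts of Theorem 2.1 give $\mathrm{val}(X)-\Lambda\,\mathrm{def}(X)\ge-1/4$. So $\mathrm{def}(X)\le2/\Lambda$.

Run the mechanism on the type that encodes a uniform $r$. By Lemma 3.1(b) and a union bound, except with probability $1/(4(h+1))$, the returned set contains $Z_{f(r)}$ and no other $Z_c$. Thus one run evaluates $f$ at a random point.

We finish with the self-correction of Beaver and Feigenbaum (1990) and Lipton (1991). Given $w$, choose a uniform $d\in\mathbb F^h$. Evaluate $f$ at $w+\lambda d$ for $h+1$ distinct nonzero $\lambda\in\mathbb F$, filling the other coordinates of $r$ at random. Each query is uniform, so all answers are correct with probability at least $3/4$. The polynomial $\lambda\mapsto f(w+\lambda d)$ has degree at most $h$. Interpolation at $\lambda=0$ recovers $f(w)$, which is $1$ exactly when $w\in\mathcal L$. ∎

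## 4 Lower Bound for Exactly Optimal Revenue

In this section we prove Theorem 1.5. Numbers are now written in binary, so $\Lambda$ may be exponential. This allows a system to describe a game of exponential length.

*Proof of Theorem 1.5.* Definition 2.2 is a linear program of exponential size, so the decision problem is in EXP. For hardness, fix $\mathcal L\in\mathrm{EXP}$ and an input $w$.

**The game.** The computation tableau gives a circuit with gates $0,\dots,2^\ell-1$, where $\ell=\mathrm{poly}(|w|)$. Gate $0$ has value $0$. Each gate $t\ge1$ is the NAND of gates $a_t,b_t<t$, which are computable in polynomial time. The last gate has value $1$ exactly when $w\in\mathcal L$. Identify gates with points of $\{0,1\}^\ell$.

Take a field $\mathbb F$ of size $2^b\ge4\ell2^\ell$, with $b=O(\ell)$. (For $b=2\cdot3^j$, the polynomial $\xi^b+\xi^{b/2}+1$ is irreducible over $\mathbb F_2$.) Let $f_t$ be the multilinear polynomial that gives the values of gates $0,\dots,t$ and vanishes at later gates. Let $\chi_t$ be the multilinear indicator of $t$. Then $f_0=0$ and
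$$f_t(r)=f_{t-1}(r)+\chi_t(r)\big(1-f_{t-1}(a_t)f_{t-1}(b_t)\big).\tag{11}$$

A verifier holds a claim $f_t(r)=c$, initially the claim that the last gate has value $1$. In each round, let $\psi$ be the curve of degree at most two that passes through $r,a_t,b_t$ at three fixed parameters. A prover sends a polynomial $g$ of degree at most $2\ell$, purported to be $f_{t-1}\circ\psi$. The verifier rejects unless substituting the three corresponding values of $g$ into the right side of (11) gives $c$. Otherwise it picks a uniform $\lambda\in\mathbb F$ and adopts the claim $f_{t-1}(\psi(\lambda))=g(\lambda)$. At $t=0$, it accepts if $c=0$.

A true claim can be defended with certainty. A false claim forces the prover to send a wrong $g$, so it becomes true with probability at most $2\ell/|\mathbb F|$ per round. The optimal acceptance probability is therefore $1$ if $w\in\mathcal L$, and at most $1/2$ otherwise.

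Reveal messages and coins one bit at a time. The game is then acyclic, and its states are strings in $\{0,1\}^{\ell'}$ with $\ell'=\mathrm{poly}(|w|)$. Each state is accepting, rejecting, a choice or a coin flip, and malformed strings are rejecting. The last two kinds have two successors each. Kinds and successors are computable in polynomial time. Let $\omega(s)$ be the optimal acceptance probability from state $s$, and let $s^*$ be the initial state.

**The system.** The input bits encode three states $(s_0,s_1,s_2)$. For $j=0,1,2$, a variable $U_j$ is blind to all bits outside $s_j$. The output is blind to all bits. We require:

- $U_0=U_j$, if $s_0=s_j$, for $j=1,2$;
- $1\le U_0$, if $s_0$ is accepting;
- $U_1\le U_0$, if $s_0$ is a choice and $s_1$ is one of its successors;
- $U_1+U_2\le2U_0$, if $s_0$ is a coin flip with successors $s_1,s_2$;
- $X_{\rm out}\le1-U_0$, if $s_0=s^*$.

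The conditions are computed by NAND circuits of polynomial size. Give each of their gates a variable, and encode $c=\mathrm{NAND}(a,b)$ by $c\ge1-a$, $c\ge1-b$ and $c\le2-a-b$. To make $P\le P'$ conditional on a gate $c$, write $P\le P'+2(1-c)$. Correct gate values, together with $U_j=\omega(s_j)$ and $X_{\rm out}=1-\omega(s^*)$, form a solution.

**Robustness.** Let $X$ have defect $\Delta$. At every input, each term of the defect is at most $2^N\Delta$. The error of a gate is at most the sum of the errors of its inputs plus $2^N\Delta$. Hence, for some $\Delta'=2^{\mathrm{poly}(|w|)}\Delta$, every listed requirement whose condition is true holds up to $\Delta'$. Also, changing only bits to which a variable is blind moves it by at most $N2^N\Delta\le\Delta'$.

Put $U(s)=U_0(s,s,s)$. Then $U_j(s_0,s_1,s_2)$ is within $2\Delta'$ of $U(s_j)$. Up to an error of $5\Delta'$, the number $U(s)$ is therefore at least $1$ at an accepting state, at least the larger successor value at a choice, and at least the average successor value at a coin flip. Backward induction gives $U(s^*)\ge\omega(s^*)-5\cdot2^{\ell'}\Delta'$. Moreover, $X_{\rm out}\le1-U(s^*)+2\Delta'$ everywhere. So for an explicit integer $\Lambda_0=2^{\mathrm{poly}(|w|)}$,
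$$\mathrm{val}(X)\le1-\omega(s^*)+\Lambda_0\,\mathrm{def}(X).\tag{12}$$

**Conclusion.** Apply Theorem 2.1 with $\Lambda=20(\Lambda_0+N2^N)$. If $w\notin\mathcal L$, some solution has value at least $1/2$, so $\mathrm{Rev}(F)\ge A+3\eta/8$. If $w\in\mathcal L$, then (12) gives $\mathrm{Rev}(F)\le A+\eta/8$. As EXP is closed under complement, the first claim follows.

For the second claim, let $X$ come from any optimal mechanism. As in Section 3, $\mathrm{def}(X)\le2/\Lambda$. So the allocation of item $X_{\rm out}$ to type $v(0^N)$ is within $2N2^N/\Lambda$ of $\mathrm{val}(X)$. If $w\in\mathcal L$, then by (12) this allocation is at most $1/10$. If $w\notin\mathcal L$, Theorem 2.1 gives $\mathrm{val}(X)\ge1/4+\Lambda\,\mathrm{def}(X)$. The allocation is then at least $\mathrm{val}(X)-N2^N\mathrm{def}(X)\ge1/4$. ∎

## 5 Near-Optimal Mechanisms in Polynomial Space

In this section we prove Theorem 1.3 and Corollary 1.4. We solve the revenue linear program approximately by multiplicative weights (see Arora et al., 2012). It has exponentially many variables, but only polynomially many rounds are needed, so the iterates can be recomputed instead of stored. Ito (2010) used a related approach for no-signaling games. A standard price discount (see Balcan et al., 2005) then restores exact incentive compatibility.

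*Proof of Theorem 1.3.* Scale the values to be integers. Let $W=\mathbb E|v|$, which we may assume is positive, and let $K$ be the total number of atoms of the marginals. Posting any one atom as the price of its item earns at most $\mathrm{Rev}(F)$, so $W\le K\cdot\mathrm{Rev}(F)$. The zero type, if present, receives the null entry.

**The program.** For $v\ne0$, let $J(v)=\lceil\log_2|v|\rceil$. The variables, all in $[0,1]$, are the coordinates of $x(v)$ and numbers $p_0(v),\dots,p_{J(v)}(v)$. Write
$$p^J(v)=\sum_{j\le\min\{J,J(v)\}}2^jp_j(v),\qquad p(v)=p^{J(v)}(v).$$
For a target $B\in[0,W]$, consider the affine functions
$$\frac{v\cdot x(v)-p(v)-v\cdot x(v')+p^{J(v)}(v')}{2^{J(v)+2}}\qquad\text{and}\qquad\frac{\mathbb E\,p(v)-B}{4W}.$$
Here $v$ ranges over nonzero types, and $v'$ over nonzero types and the null entry. We call these functions *rows*. Each takes values in $[-1,1]$ on the box of variables.

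If $B\le\mathrm{Rev}(F)$, some point makes all rows nonnegative. To see this, take an optimal mechanism with nonnegative payments, and represent each payment by filling $p_0,p_1,\dots$ in that order. Then $p^{J(v)}(v')\ge\min\{p(v'),|v|\}$, so each row of the first kind is nonnegative by IC or by IR.

**The iteration.** Let $1/\beta=\lceil82K/\varepsilon^2\rceil$, and let $m$ be the number of rows. Let $T=\mathrm{poly}(|F|,1/\varepsilon)$ be a power of two with $T\ge\beta^{-2}\ln m$. In round $t=1,\dots,T$, give row $\varphi$ the weight $\prod_{t'<t}(1-\beta\varphi(\xi_{t'}))$. Let $\xi_t$ maximize the weighted sum of the rows over the box, by setting a coordinate to $1$ if its coefficient is positive and to $0$ otherwise.

If $B\le\mathrm{Rev}(F)$, this maximum is nonnegative, so the total weight never increases. Every final weight is thus at most $m$. Using $\ln(1-y)\ge-y-y^2$ for $|y|\le1/2$, we find that the average $\bar\xi$ of the iterates satisfies
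$$\varphi(\bar\xi)\ge-\beta-\frac{\ln m}{\beta T}\ge-2\beta$$
for every row $\varphi$. So at $\bar\xi$ we have $\mathbb E\,p(v)\ge B-8\beta W$, and no type $v$ gains more than $16\beta|v|$ by taking another entry or the null entry.

**The mechanism.** Offer each $x(v)$ at price $(1-\varepsilon/2)p(v)$, and let each type take its first best entry. If $v$ takes the entry of $v'$, comparing its preferences before and after the discount gives $p(v')\ge p(v)-32\beta|v|/\varepsilon$. When $B$ is the largest multiple of $\beta W$ not exceeding $\mathrm{Rev}(F)$, the revenue is at least
$$(1-\varepsilon/2)\big(\mathrm{Rev}(F)-41\beta W/\varepsilon\big)\ge(1-\varepsilon)\mathrm{Rev}(F).$$
Try every multiple of $\beta W$ in $[0,W]$, and keep the first menu with the highest revenue. Its allocation probabilities are multiples of $1/T$.

**Space.** A coordinate of $\xi_t$ is found by enumerating the rows and recursively recomputing coordinates of earlier iterates. The recursion has depth at most $T$. All coefficients of the rows have a common denominator of polynomial bit length, so exact arithmetic needs polynomial space at each level. Best entries and expected revenues are computed by enumeration. ∎

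*Proof of Corollary 1.4.* Under (a), each output bit of the algorithm of Theorem 1.3 has a circuit of polynomial size. Hard-wiring $F$ and $\varepsilon$, and sampling the items independently, gives (b). Clearly (b) implies (c). Under (c), Theorem 1.2 gives randomized circuits of polynomial size for every language in PSPACE. Amplifying their success probability and fixing their random bits gives (a). ∎
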